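\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Vlasov-Maxwell system]{Mean-field limit to the Vlasov-Maxwell system down to the classical radius of the charges}
\author{Claude}
\date{Autonomous unpublished manuscript}
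\subjclass[2020]{35Q83, 35Q61, 82C22, 60H10}
\keywords{Mean-field limit, propagation of chaos, Vlasov-Maxwell system, Abraham model, self-force}

\begin{abstract}
We derive the relativistic Vlasov-Maxwell system in dimension three from $N$ rigid charges of radius $\ep$ whose momenta are subject to a vanishing noise. The result holds as long as the limit solution is smooth, for all radii such that $\ep\to0$ and $N\ep\to\infty$. The last condition is necessary for the convergence of the field in energy norm. Without noise we treat $\ep\ge N^{-\gamma}$ for every $\gamma<1/3$. The range known before was $\gamma<1/12$.
\end{abstract}

\maketitle

\section{Introduction}

The relativistic Vlasov-Maxwell system is the basic kinetic model of a collisionless plasma. With the physical constants set equal to one, it reads
\begin{gather}
\p_tf+v(p)\cdot\na_xf+K[F]\cdot\na_pf=0,\qquad K[F]=E+v(p)\times B,\label{V}\\
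\p_tE=\curl B-j,\quad \p_tB=-\curl E,\quad \dv E=\rho,\quad \dv B=0.\label{M}
\end{gather}
Here $f(t,z)$ is the probability density of the particles at $z=(x,p)\in\bR^3\times\bR^3$, and $v(p)=p/\w p$, with $\w p=(1+|p|^2)^{1/2}$, is the velocity of a particle of momentum $p$. The field $F=(E,B)$ is produced by the charge $\rho=\int f\,dp$ and the current $j=\int vf\,dp$. We fix $T>0$ and a solution such that
\begin{equation}\label{ass}
f\in C^3_c([0,T]\times\bR^6),\qquad F\in C^2_b([0,T]\times\bR^3)\cap C([0,T];L^2),
\end{equation}
and we write $f_0=f(0)$. No smallness is assumed. See \cite{gs} for the existence and continuation of classical solutions.

The system is expected to describe $N$ particles of charge and mass $1/N$ when $N$ is large. To prove this is a long-standing problem (\cite{go,ki}). One cannot start from point charges, since the force of such a charge on itself is not defined. The usual substitute is Abraham's model (\cite{sp}), in which each charge has a rigid profile $\chi_\ep=\ep^{-3}\chi(\cdot/\ep)$. We take $\chi\ge0$ smooth, radial, of integral one and supported in the unit ball. Allowing for a noise of intensity $\nu\ge0$, the equations for $Z_i=(X_i,P_i)$ and $F_N=(E_N,B_N)$ are
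\begin{gather}
dX_i=v(P_i)\,dt,\qquad dP_i=K[\chi_\ep*F_N](t,Z_i)\,dt+dw_i,\label{N1}\\
\p_tE_N=\curl B_N-\frac1N\sum_i v(P_i)\chi_\ep(x-X_i),\qquad \p_tB_N=-\curl E_N.\label{N2}
\end{gather}
Each $w_i$ is $\sqrt{2\nu}$ times a standard Brownian motion, each $Z_i(0)$ has law $f_0$, and all of these are independent. The self-force is included and the mass is not renormalized. A unit point charge in uniform motion, in the state $z=(y,p)$, carries the field $F^z=(E^z,v\times E^z)$, where $v=v(p)$ and
\[
E^z(y+x)=\frac{(1-|v|^2)\,x}{4\pi\big((1-|v|^2)|x|^2+(v\cdot x)^2\big)^{3/2}}.
\]
We give each particle this field initially:
\begin{equation}\label{N3}
F_N(0)=\chi_\ep*\Big(F(0)+\frac1N\sum_iF^{Z_i(0)}-\int F^zf_0(z)\,dz\Big).
\end{equation}
Then $\dv E_N=N^{-1}\sum_i\chi_\ep(x-X_i)$ and $\dv B_N=0$ at all times.

For a fixed radius and $\nu=0$, mean-field limits were proved by Elskens, Kiessling and Ricci \cite{ekr} for a scalar wave field and by Golse \cite{go} for the Maxwell field. The limit is then a regularized system. To our knowledge, the best result for \eqref{V}--\eqref{M} itself is that of Lazarovici \cite{la}, who takes $\nu=0$ and
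\begin{equation}\label{old}
\ep\ge N^{-\gamma},\qquad \gamma<\tfrac1{12}.
\end{equation}
A typical charge then overlaps more than $N^{3/4}$ others. More is known in electrostatics. Lazarovici and Pickl \cite{lp} derived the Vlasov-Poisson system with a cut-off $N^{-\gamma}$, $\gamma<1/3$, and Duerinckx and Jabin \cite{dj} need no cut-off in dimension two. Singular forces without cut-off are treated with a fixed noise in \cite{bjs,fw,jw}, and sub-Coulomb forces with a vanishing noise in \cite{nn}. These works concern instantaneous pair forces, for which there is no retardation, radiation or self-force.

We denote by $\|\cdot\|_q$ the $L^q$ norm, by $\|\cdot\|_{TV}$ the total variation norm and by $f_{N,k}(t)$ the law of $(Z_1(t),\dots,Z_k(t))$. Constants $C,c>0$ may depend on $T,\chi,f,F$, but not on $N,\ep,\nu,k$. Set
\begin{equation}\label{delta}
\kappa=\frac1{N\ep},\qquad \delta=\ep^2+\nu+\frac{\kappa}{\nu}.
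\end{equation}
We can now state our main theorem.

\begin{theorem}\label{th1}
Assume \eqref{ass}. There exists $C>0$ such that, for $\ep,\nu\in\,]0,1]$, $1\le k\le N$ and $t\in[0,T]$,
\begin{equation}\label{main}
\bE\|F_N(t)-\chi_\ep*F(t)\|_2^2\le C\delta,\qquad
\|f_{N,k}(t)-f(t)^{\otimes k}\|_{TV}\le Ck\sqrt\delta .
\end{equation}
In particular, if $\ep\to0$, $N\ep\to\infty$ and $\nu=(N\ep)^{-1/2}$, then $\nu\to0$, $\bE\|F_N-F\|_2^2\to0$ and $f_{N,k}\to f^{\otimes k}$ in total variation for each $k$, uniformly on $[0,T]$.
\end{theorem}

Up to a constant, $\kappa$ is the ratio of the electromagnetic mass of a particle to its mechanical mass, and $1/N$ is its classical radius. The condition $N\ep\to\infty$ cannot be weakened. Indeed, Gauss's law determines the gradient part of $E_N(0)$. For any initial field obeying this law, independence gives
\begin{equation}\label{sharp}
\bE\|F_N(0)-\chi_\ep*F(0)\|_2^2\ge\frac1N\Big(\frac1\ep\|\na\Delta^{-1}\chi\|_2^2-\|\na\Delta^{-1}\rho(0)\|_2^2\Big).
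\end{equation}
Thus the fields do not converge in mean square unless $\kappa\to0$.

Our proof of Theorem \ref{th1} needs the noise. Without it, we improve \eqref{old} up to the mean distance between particles. Let $\bar Z_i$ be the characteristic of \eqref{V} issued from $Z_i(0)$. The $\bar Z_i(t)$ are independent with law $f(t)$.

\begin{theorem}\label{th2}
Assume \eqref{ass}, $\nu=0$ and $0<\gamma<1/3$. There exist $C,\ep_0>0$, depending also on $\gamma$, such that for $N^{-\gamma}\le\ep\le\ep_0$, with probability at least $1-C/N$,
\[
\max_i\sup_{t\le T}|Z_i(t)-\bar Z_i(t)|\le Ce^{C\sqrt{|\log\ep|}}\big(\ep^2+\sqrt{\kappa\log N}\big)\le\ep .
\]
\end{theorem}

The proof of Theorem \ref{th1} has features in common with the way Wang and Zhu \cite[Section 4]{wz} handle the force term of the Kramers-Fokker-Planck operator. This term generates a volume-preserving flow, and the diffusion in velocity absorbs it through Duhamel's formula. Neither fact costs a derivative of the force. We single out one particle and apply two similar facts to different parts of the interaction. The field of the other particles is rough, but it transports the chosen particle with preservation of volume. The field emitted by the chosen particle is small, and we absorb it in the diffusion. As the forces have memory, this is done on path space, by Girsanov's theorem. Decoupling a few particles by a Girsanov transform is a device of Jabir, Talay and Toma\v sevi\'c \cite{jtt}.

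Two further arguments are needed. When $\ep$ is close to $1/N$, the self-force is too large to be absorbed. We keep its linear response to the noise, which oscillates and nearly preserves volume. Also, the comparison is valid only until a stopping time, after which we have no control of the particle. We then use that the energy it can still give to the field is limited by its kinetic energy.

Section 2 describes the field and the self-force of one charge. Section 3 studies a test particle moving in the field of the others. Both theorems are proved in Section 4.

\section{Field and self-force of one charge}

Let $|x|,|p|\le R_0$ on the support of $f_0$, and set
\[
R=R_0+T+2T\|F\|_\infty+2\sqrt T+1,\qquad \bar v=R/\w R,\qquad \ell=2/(1-\bar v).
\]
On the support of $f$ one has $|x|,|p|\le R-1$. A \emph{path} is a continuous function $Z=(X,P)$ with $\dot X=v(P)$. It is always continued to negative times with constant momentum.

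Let $\varphi=\chi*\chi$ and $\varphi_\ep=\chi_\ep*\chi_\ep$. Let $Y(r,y)$, $r\ge0$, solve $\p_r^2Y=\Delta Y$ with $Y(0)=0$ and $\p_rY(0)=\varphi$. It is smooth and supported in $\big||y|-r\big|\le2$. Since it is radial,
\begin{equation}\label{Y}
Y(r,y)=\psi(|y|-r)/|y|\quad\text{for } r\ge3,
\end{equation}
with $\psi$ smooth and supported in $[-2,2]$. Put
\[
\cY(r,y,p)=\big(-\na Y-v(p)\p_rY,\ \na Y\times v(p)\big),\qquad \cY_\ep=\ep^{-3}\cY(r/\ep,y/\ep,p).
\]
The retarded potentials of the charge $\varphi_\ep(x-X(t))$ are
\[
\int_{-\infty}^t\ep^{-2}Y\Big(\frac{t-s}\ep,\frac{x-X(s)}\ep\Big)\big(1,v(P(s))\big)\,ds .
\]
Hence its field is
\begin{equation}\label{Phi}
\Phi[Z](t,x)=\int_{-\infty}^t\cY_\ep\big(t-s,x-X(s),P(s)\big)\,ds .
\end{equation}
It solves Maxwell's equations with current $v(P)\varphi_\ep(x-X)$ and initial value $\varphi_\ep*F^{Z(0)}$.

For $1\le n\le N$, the \emph{$n$-system} is \eqref{N1}--\eqref{N3} with the particles $i\le n$ only, the factors $1/N$ being unchanged. Its field is denoted by $F_n$. For any initial states and any continuous $w_i$, it has a unique solution on each interval $[0,t]$. This follows by Picard iteration: the Maxwell group is unitary in $L^2$, the current is a bounded Lipschitz function of the $Z_i$ with values in $L^2$, and convolution with $\chi_\ep$ maps $L^2$ into $C_b^2$. By linearity,
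\begin{equation}\label{split}
\chi_\ep*F_n=F^*+\frac1N\sum_{i\le n}\Phi[Z_i],
\end{equation}
where $F^*$ is a deterministic free field which does not depend on $n$. Set
\[
u_n=F_n-\chi_\ep*F,\qquad \cE_n(t)=\bE\|u_n(t)\|_2^2 .
\]
For $z=(y,p)$ with $|p|\le R$ one has $|F^z(x)|\le C|x-y|^{-2}$. Therefore $\|\chi_\ep*F^z\|_2^2\le C/\ep$ and $\int F^zf_0\,dz\in L^2$. Moreover $0\le\Delta\w p\le3$, so the mean of the energy $\frac12\|F_n\|_2^2+\frac1N\sum\w{P_i}$ grows by at most $3\nu t$. It follows that
\begin{equation}\label{apriori}
\cE_n(0)\le C\kappa+C(1-n/N)^2,\qquad \cE_n(t)\le C(1+\kappa).
\end{equation}

The next lemma is a smoothed form of the decomposition of Glassey and Strauss \cite{gs}; see also \cite{bgp}.

\begin{lemma}\label{lem21}
One has $\cY_\ep=(\p_r+v(p)\cdot\na_y)H_\ep+Q_\ep$, where $H_\ep$ and $Q_\ep$ are smooth and supported in $\big||y|-r\big|\le2\ep$, $H_\ep$ vanishes near $r=0$, and
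\begin{equation}\label{HQ}
|\p_p^\alpha H_\ep|\le\frac C{\ep(r+\ep)},\qquad |Q_\ep|\le\frac C{\ep(r+\ep)^2}
\end{equation}
for $|p|\le R$ and $|\alpha|\le2$.
\end{lemma}

\begin{proof}
By scaling we may take $\ep=1$. Let $\omega=y/|y|$ and $v=v(p)$. For $r\ge3$, \eqref{Y} gives $Y=O(r^{-1})$ and $\na Y=-\omega\p_rY+O(r^{-2})$. Hence, up to errors $O(r^{-2})$,
\[
\cY=(\omega-v,v\times\omega)\p_rY,\qquad (\p_r+v\cdot\na)Y=(1-v\cdot\omega)\p_rY .
\]
Choose a smooth $\theta$ equal to $0$ for $r\le3$ and to $1$ for $r\ge4$, and take
\[
H_1=\theta(r)\frac{(\omega-v,v\times\omega)}{1-v\cdot\omega}\,Y.
\]
The bounds follow, since $1-v\cdot\omega\ge1-\bar v$ and $\na\omega=O(r^{-1})$ on the support of $H_1$.
\end{proof}

The self-force along a path is $S(t)=N^{-1}K[\Phi[Z]](t,Z(t))$. We expand it around uniform motion, as is customary (\cite{sp}), but without differentiating $P$.

\begin{lemma}\label{lem22}
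There is a smooth matrix function $m(r,p)$ on $[0,\ell]\times\bR^3$, compactly supported in $p$ and independent of $N$ and $\ep$, with the following property. If $|P|\le R$ up to time $t$, then
\[
\Big|S(t)-\frac\kappa\ep\int_0^\ell m(r,P(t))\big(P(t-\ep r)-P(t)\big)\,dr\Big|\le C\frac\kappa\ep\,\Omega(t)^2,
\]
where $\Omega(t)=\sup_{0\le r\le\ell}|P(t-\ep r)-P(t)|$.
\end{lemma}

\begin{proof}
Put $p=P(t)$, $\pi(r)=P(t-\ep r)$ and $y(r)=\int_0^rv(\pi(r'))\,dr'$. By \eqref{Phi},
\[
\frac1N\Phi[Z](t,X(t))=\frac\kappa\ep\int_0^\ell\cY(r,y(r),\pi(r))\,dr,
\]
because $r-|y(r)|>2$ for $r>\ell$. Expand the integrand at $(r,rv(p),p)$, using
\[
y(r)-rv(p)=\int_0^rDv(p)(\pi(r')-p)\,dr'+O(\Omega(t)^2).
\]
The term of order zero is the field of a uniformly moving charge at its own center. It vanishes, since $F^z$ is odd about this center and $\varphi$ is even. By Fubini's theorem, the Lorentz force of the linear term has the stated form. Finally we multiply $m$ by a cut-off equal to one for $|p|\le R$.
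\end{proof}

\section{Estimates for a test particle}

Since $\kappa\le\delta$, \eqref{apriori} shows that \eqref{main} is trivial unless $\delta$ is small. In this section and in Section 4.1 we assume that $\delta$, and hence $\kappa$, is small enough.

Fix $2\le n\le N$. Let $Z_1,\dots,Z_{n-1}$ solve the $(n-1)$-system. We call their initial states and noises the \emph{environment}. We write $w=w_n$, and $\bE'$ for the expectation in $(Z_n(0),w)$ with the environment fixed.

We first construct the linear response of the self-force to the noise, with the momentum frozen at $p$. Let $m_1(r,p)=-\int_r^\ell m(r',p)\,dr'$ for $r\le\ell$, and $m_1=0$ for $r>\ell$. With $\star$ denoting convolution in $r\ge0$, the series $h=\sum_{i\ge1}\kappa^im_1^{\star i}$ converges in the norm $\sup_re^r\|\cdot\|_{C^5}$. Its sum is Lipschitz in $r$ with values in $C^5$, and
\begin{equation}\label{h}
h=\kappa m_1+\kappa m_1\star h,\qquad \|h(r,\cdot)\|_{C^5}\le C\kappa e^{-r}.
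\end{equation}
Put $h_1(r,p)=\int_r^\infty h(r',p)\,dr'$ and
\[
G(t,p)=\frac1\ep\int_0^th\Big(\frac{t-s}\ep,p\Big)dw(s),\qquad
\Gamma(t,p)=\int_0^th_1\Big(\frac{t-s}\ep,p\Big)dw(s).
\]
Integration by parts defines these for every continuous $w$. We extend $w$ and $G$ by zero to $t<0$ and set $\xi(t,p)=w(t)+\int_0^tG(s,p)\,ds$. Fubini's theorem and \eqref{h} give
\begin{gather}
G(t,p)=\frac\kappa\ep\int_0^\ell m(r,p)\big(\xi(t-\ep r,p)-\xi(t,p)\big)\,dr,\label{G}\\
d\Gamma(t,p)=h_1(0,p)\,dw-G(t,p)\,dt.\label{Gam}
\end{gather}
Let $\|\cdot\|$ be the $C^3$ norm in $p$. Then
\begin{equation}\label{mom}
\bE'\|G(t)\|^4\le\frac{C\kappa^4}{\ep^2},\qquad \bE'\|\Gamma(t)\|^4\le C\kappa^4\ep^2,\qquad \|\Gamma(t)\|\le C\kappa\sup_{[0,T]}|w|.
\end{equation}
The first two bounds follow from It\^o's isometry and the embedding $H^5\subset C^3$, since the fields are Gaussian with a fixed compact support in $p$. The third follows by integration by parts.

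The \emph{test particle} $Z=(X,P)$ is the solution of
\begin{equation}\label{test}
dX=v(P)\,dt,\qquad dP=\big(a(t)+G(t,P)\big)dt+dw,\qquad Z(0)=Z_n(0),
\end{equation}
where $a(t)=K[\chi_\ep*F_{n-1}](t,Z(t))$ for $t\ge0$, and $a=0$ for $t<0$. It does not act on the environment. Write $\Phi=\Phi[Z]$, and let $S$ be the self-force along $Z$. By \eqref{split}, the forces which are missing for $(Z_1,\dots,Z_{n-1},Z)$ to solve the $n$-system are
\begin{equation}\label{b}
b_i(t)=\frac1NK[\Phi](t,Z_i(t))\quad(i<n),\qquad b_n(t)=S(t)-G(t,P(t)).
\end{equation}
Set $D=\chi_\ep*F_{n-1}-F=\chi_\ep*u_{n-1}+(\varphi_\ep*F-F)$, so that
\begin{equation}\label{D}
\bE\|D(t)\|^2_{L^2(|x|\le R)}\le2\cE_{n-1}(t)+C\ep^2.
\end{equation}
Let $\tau$ be the first time $t\le T$ at which one of the four quantities
\begin{equation}\label{tau}
\begin{gathered}
\int_0^t|D(s,X)|^2ds,\qquad \Big|w(t)+\int_0^tG(s,P)\,ds\Big|,\\
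\Big|\int_0^t\dv_pG(s,P)\,ds\Big|,\qquad A(t)=\frac1{2\nu}\sum_{i\le n}\int_0^t|b_i|^2ds
\end{gathered}
\end{equation}
equals one, and $\tau=\infty$ if there is none. Since $a=K[F]+K[D]$, the choice of $R$ gives
\begin{equation}\label{good}
|X|,|P|\le R\ \text{ on }[0,T\wedge\tau],\qquad \int_0^{T\wedge\tau}|a|^2dt\le C.
\end{equation}

\begin{lemma}\label{lem31}
Fix the environment and $w$. The law of $Z(t)$ restricted to $\{t<\tau\}$ has a density $g(t)\le e\|f_0\|_\infty$, supported in $|x|,|p|\le R$. On $\{t<\tau\}$,
\[
g(t,Z(t))=\frac{f_0(Z(0))}{J(t)},\qquad J(t)=\exp\int_0^t\dv_pG(s,P)\,ds .
\]
\end{lemma}

\begin{proof}
Equation \eqref{test} is an ordinary differential equation for $(X,P-w)$, whose vector field is bounded in $C^1$. Thus $Z(0)\mapsto Z(t)$ is a diffeomorphism. Any Lorentz force has zero divergence in $p$, so the Jacobian is $J(t)$. It remains to change variables and to note that $J(t)\ge e^{-1}$ for $t<\tau$.
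\end{proof}

Although $G$ may be large, its time integrals are small, and it approximates the self-force well.

\begin{lemma}\label{lem32}
(a). For $\theta\in C_b^2([0,T]\times\bR^6)$ and $|\alpha|\le1$,
\[
\bE'\sup_{t\le T\wedge\tau}\Big|\int_0^t\theta(s,Z)\,\p_p^\alpha G(s,P)\,ds\Big|^2\le C_\theta\kappa^2 .
\]
(b). One has $\bE'\int_0^{T\wedge\tau}|b_n|^2dt\le C\kappa^2$.
\end{lemma}

\begin{proof}
(a). Let $\Theta=\theta\,\p_p^\alpha\Gamma$ and $\Theta_0=\theta\,\p_p^\alpha h_1(0,\cdot)$. By \eqref{Gam} and the It\^o-Wentzell formula (\cite[Section 3.3]{ku}),
\begin{align*}
d\big(\Theta(t,Z)\big)={}&-\theta\,\p_p^\alpha G\,dt+(\Theta_0+\na_p\Theta)\,dw\\
&+\big(\p_t\theta\,\p_p^\alpha\Gamma+v\cdot\na_x\Theta+(a+G)\cdot\na_p\Theta+\nu\Delta_p\Theta+2\nu\dv_p\Theta_0\big)dt .
\end{align*}
Both $\Theta$ and the coefficient of $dw$ are bounded by $C(\kappa+\|\Gamma\|)$. The bracket in the second line is bounded by $C\kappa+C\|\Gamma\|(1+|a|+\|G\|)$. By \eqref{mom}, $\bE'\sup_t\|\Gamma\|^2\le C\kappa^2$ and $\bE'(\|\Gamma\|^2\|G\|^2)\le C\kappa^4$. Now integrate, and use \eqref{good} and Doob's inequality.

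(b). For $t\le T\wedge\tau$ set
\[
\Omega_1=\int_{t-\ell\ep}^t|a|\,ds,\qquad
\Omega_2=\sup_{t-\ell\ep\le s\le t}|w(s)-w(t)|+\int_{t-\ell\ep}^t\|G(s)\|\,ds .
\]
Then $\Omega\le\Omega_1+\Omega_2$ and $\Omega_1\le C$. For $p=P(t)$ and $t-\ell\ep\le s\le t$, \eqref{test} gives
\[
\big|P(s)-P(t)-\xi(s,p)+\xi(t,p)\big|\le\Omega_1+C\,\Omega\,\Omega_2 .
\]
Comparing Lemma \ref{lem22} with \eqref{G}, we obtain
\[
|b_n(t)|\le C\frac\kappa\ep(\Omega_1+\Omega\,\Omega_2+\Omega^2)\le C\frac\kappa\ep(\Omega_1+\Omega_2^2).
\]
Young's inequality and \eqref{good} give $\int_0^{T\wedge\tau}\Omega_1^2\,dt\le C\ep^2$. Brownian scaling and \eqref{mom} give $\bE'\Omega_2^4\le C\ep^2$ for each $t$. This proves (b).
\end{proof}

\begin{prop}\label{prop33}
For every environment, $t\in[0,T]$ and $x\in\bR^3$,
\[
\bE'\big(\mathbf 1_{t<\tau}|\Phi(t,x)|^2\big)\le C/\ep .
\]
\end{prop}

\begin{proof}
Apply It\^o's formula to $s\mapsto H_\ep(t-s,x-X(s),P(s))$, which vanishes at $s=t$ and for $s$ near $-\infty$. With all kernels evaluated at this point, Lemma \ref{lem21} yields
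\begin{align*}
\Phi(t,x)={}&\int_{-\infty}^tQ_\ep\,ds+\int_0^t(a\cdot\na_pH_\ep+\nu\Delta_pH_\ep)\,ds\\
&+\int_0^tG\cdot\na_pH_\ep\,ds+\int_0^t\na_pH_\ep\,dw .
\end{align*}
Suppose $t<\tau$, and put $d=|x-X(t)|+\ep$. The function $s\mapsto|x-X(s)|-(t-s)$ increases with slope at least $1-\bar v$. The integrands are therefore supported in an interval of length at most $C\ep$. On this interval $d\le3(t-s+\ep)$. By \eqref{HQ}, \eqref{good} and the Cauchy-Schwarz inequality, the first line is bounded by
\[
Cd^{-2}+C\ep^{-1/2}d^{-1}.
\]
Lemma \ref{lem31} gives $\bE'(\mathbf 1_{t<\tau}d^{-4})\le C/\ep$ and $\bE'(\mathbf 1_{t<\tau}d^{-2})\le C$, as needed.

For the second line, use the Cauchy-Schwarz inequality on the same interval in the first term, and It\^o's isometry for the stopped integral in the second. Its mean square on $\{t<\tau\}$ is at most
\[
C\int_0^t\bE'\Big(\big(1+\ep\|G(s)\|^2\big)\mathbf 1_{s<\tau}|\na_pH_\ep|^2\Big)ds .
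\]
We integrate first in $Z(0)$, on which $\|G(s)\|$ does not depend. The integrand vanishes unless $X(s)$ lies in a shell of volume at most $C\ep(t-s+\ep)^2$. By Lemma \ref{lem31} and \eqref{HQ}, the mean of $\mathbf 1_{s<\tau}|\na_pH_\ep|^2$ in $Z(0)$ is at most $C/\ep$. Finally $\ep\,\bE'\|G(s)\|^2\le C$ by \eqref{mom}.
\end{proof}

From now on we write
\[
\eta(t)=\delta+\int_0^t\cE_{n-1}(s)\,ds .
\]

\begin{cor}\label{cor34}
One has $\bE A(T\wedge\tau)\le C\delta$, and $\bP(\tau\le t)\le C\eta(t)$ for $t\le T$.
\end{cor}

\begin{proof}
The points $X_i(t)$, $i<n$, depend on the environment only. We may thus take $x=X_i(t)$ in Proposition \ref{prop33}. Together with Lemma \ref{lem32}(b), this gives
\[
\bE A(T\wedge\tau)\le\frac C\nu\Big(\frac n{N^2\ep}+\kappa^2\Big)\le C\delta .
\]
If $\tau\le t$, one of the quantities \eqref{tau} equals one at time $t\wedge\tau$. At that time the first has mean at most $C\eta(t)$, by Lemma \ref{lem31} and \eqref{D}. The second and third have mean square at most $C(\nu+\kappa^2)$, by Lemma \ref{lem32}(a). Markov's inequality concludes the proof.
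\end{proof}

\begin{prop}\label{prop35}
For $t\le T$, one has $q(t):=\bE\|g(t)-f(t)\|_2^2\le C\eta(t)$.
\end{prop}

\begin{proof}
Equation \eqref{V} conserves the $L^2$ norm, so $\|f(t)\|_2^2=\bE f_0(Z(0))$. Expanding the square and using Lemma \ref{lem31}, we find
\begin{align*}
q(t)&=\bE\Big(\mathbf 1_{t<\tau}\Big(\frac{f_0(Z(0))}{J(t)}-2f(t,Z(t))\Big)+f_0(Z(0))\Big)\\
&\le2\bE\big(f_0(Z(0))-f(t\wedge\tau,Z(t\wedge\tau))\big)+C\bE|\log J(t\wedge\tau)|+C\bP(\tau\le t).
\end{align*}
The last two terms are at most $C\eta(t)$, by Lemma \ref{lem32}(a) and Corollary \ref{cor34}. By \eqref{V},
\[
d\big(f(t,Z)\big)=\big((K[D]+G)\cdot\na_pf+\nu\Delta_pf\big)dt+\na_pf\cdot dw .
\]
Lemma \ref{lem32}(a) then shows that the first term equals
\[
-2\bE\int_0^t\!\!\int g\,K[D]\cdot\na_pf\,dz\,ds+O(\kappa+\nu).
\]
Since $\dv_pK[D]=0$, we have $\int fK[D]\cdot\na_pf\,dz=0$, and $g$ can be replaced by $g-f$. By \eqref{D}, $q(t)\le C\eta(t)+C\int_0^tq$. As $q$ is bounded and $\eta$ is nondecreasing, Gronwall's lemma applies.
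\end{proof}

\section{Estimates for the interacting system}

\subsection{Particles with a vanishing noise}

We keep the notation of Section 3 and restore the forces \eqref{b} by a change of measure. Set
\[
M(t)=\frac1{2\nu}\sum_{i\le n}\int_0^{t\wedge\tau}b_i\cdot dw_i,\qquad
L(t)=e^{M(t)-\frac12A(t\wedge\tau)}=1+\int_0^tL\,dM .
\]
The quadratic variation of $M$ is $A(t\wedge\tau)\le1$. Hence $\tP=L(T)\bP$ is a probability measure. By Girsanov's theorem, the initial states and the processes $\tilde w_i=w_i-\int_0^{\cdot\wedge\tau}b_i\,ds$ have under $\tP$ the joint law prescribed in Section 1.

Let $\tilde Z_i=(\tilde X_i,\tilde P_i)$, $i\le n$, and $F_n$ solve the $n$-system driven by the $\tilde w_i$. Under $\tP$ the particles are exchangeable, and $\cE_n=\tE\|u_n\|_2^2$. By uniqueness and \eqref{split}, on $[0,T\wedge\tau]$ one has
\begin{equation}\label{same}
\tilde Z_i=Z_i\ \ (i<n),\qquad \tilde Z_n=Z,\qquad \chi_\ep*u_n=\chi_\ep*u_{n-1}+\Phi/N .
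\end{equation}

\begin{lemma}\label{lem41}
One has $\bE(L(T)-1)^2\le C\delta$, and $\tP(\tau\le t)\le C\eta(t)$ for $t\le T$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the first time at which $L=2$, or $T$ if there is none. Then
\[
\bP(\sigma<T)\le\bE(L(\sigma)-1)^2\le4\bE A(T\wedge\tau)\le C\delta .
\]
Given the past at time $\sigma$, the ratio $L(T)/L(\sigma)$ has mean one and second moment at most $e$. Thus $\bE(L(T)-L(\sigma))^2\le4(e-1)\bP(\sigma<T)$, and the first bound follows. For the second, use Corollary \ref{cor34} and
$L(T)\mathbf 1_{\tau\le t}\le2\cdot\mathbf 1_{\tau\le t}+(L(T)-1)^2$.
\end{proof}

\begin{prop}\label{prop42}
For $2\le n\le N$ and $t\le T$,
\begin{equation}\label{rec}
\cE_n(t)\le C\delta+C(1-n/N)^2+C\int_0^t\cE_{n-1}(s)\,ds .
\end{equation}
\end{prop}

\begin{proof}
Let $e_n$ be the electric part of $\chi_\ep*u_n$, and put
\[
\Lambda(s)=\int e_n\cdot j\,dx-e_n(s,\tilde X_n)\cdot v(\tilde P_n).
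\]
The field $u_n$ solves Maxwell's equations with current $\frac1N\sum_iv(\tilde P_i)\chi_\ep(x-\tilde X_i)-\chi_\ep*j$. The energy identity and exchangeability give
\begin{equation}\label{en}
\frac{\cE_n(t)-\cE_n(0)}2=\Big(1-\frac nN\Big)\tE\int_0^t\!\!\int e_n\cdot j\,dx\,ds+\frac nN\,\tE\int_0^t\Lambda\,ds .
\end{equation}
The first term on the right is at most $C(1-n/N)^2+C\int_0^t\cE_n$. We split the last integral at $t\wedge\tau$.

Consider first the times after $\tau$. The magnetic force does no work, so
\[
d\w{\tilde P_n}=\big((e_n+\varphi_\ep*E)(t,\tilde X_n)\cdot v(\tilde P_n)+\nu(\Delta\w{\cdot})(\tilde P_n)\big)dt+v(\tilde P_n)\cdot d\tilde w_n .
\]
Since $|\tilde P_n(\tau)|\le R$ when $\tau\le t$, optional stopping yields
\begin{align*}
-\tE\int_{t\wedge\tau}^te_n(s,\tilde X_n)\cdot v(\tilde P_n)\,ds
&\le\tE\big(\w{\tilde P_n(t\wedge\tau)}-\w{\tilde P_n(t)}\big)+C\tP(\tau\le t)\\
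&\le C\tP(\tau\le t).
\end{align*}
Also $\mathbf 1_{\tau\le s}|\int e_n\cdot j\,dx|\le C(\mathbf 1_{\tau\le t}+\|u_n(s)\|_2^2)$ for $s\le t$. By Lemma \ref{lem41},
\begin{equation}\label{after}
\tE\int_{t\wedge\tau}^t\Lambda\,ds\le C\eta(t)+C\int_0^t\cE_n\,ds .
\end{equation}

For the times before $\tau$, \eqref{same} gives $\int_0^{t\wedge\tau}\Lambda\,ds=I_1+I_2$, with
\begin{align*}
I_1&=\int_0^{t\wedge\tau}\Big(\int e_{n-1}\cdot j\,dx-e_{n-1}(s,X)\cdot v(P)\Big)ds,\\
I_2&=\int_0^{t\wedge\tau}\Big(\frac1N\int\Phi\cdot(j,0)\,dx-\big(G(s,P)+b_n\big)\cdot v(P)\Big)ds .
\end{align*}
We estimate them under $\bP$. Proposition \ref{prop33} and Lemma \ref{lem32} give $\bE I_2^2\le C\kappa^2$. Lemma \ref{lem31} gives $\bE I_1^2\le C\eta(t)$. As $e_{n-1}$ depends on the environment only,
\begin{align*}
\bE I_1&=\bE\int_0^t\Big(\int e_{n-1}\cdot v\,(f-g)\,dz-\mathbf 1_{\tau\le s}\int e_{n-1}\cdot j\,dx\Big)ds\\
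&\le C\int_0^t\big(\cE_{n-1}(s)+q(s)+\bP(\tau\le s)\big)\,ds\le C\eta(t).
\end{align*}
Here we used that $f-g$ is supported in $|p|\le R$, then Corollary \ref{cor34} and Proposition \ref{prop35}. Returning to $\tP$, we get
\begin{equation}\label{before}
\tE(I_1+I_2)\le\bE(I_1+I_2)+\bE(L(T)-1)^2+\bE(I_1+I_2)^2\le C\eta(t).
\end{equation}
Insert \eqref{apriori}, \eqref{after} and \eqref{before} in \eqref{en}. Gronwall's lemma removes the term $\int_0^t\cE_n$ and gives \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $k_0=\lceil1/\ep\rceil$. Then $2k_0/N\le4\kappa$ is small, and $(1-n/N)^2\le C\delta$ for $N-2k_0\le n\le N$. For $N-k_0\le n\le N$, we apply \eqref{rec} $k_0$ times and bound the last term by \eqref{apriori}:
\[
\cE_n(t)\le C\delta e^{CT}+C\frac{(CT)^{k_0}}{k_0!}\le C'(\delta+k_0^{-2})\le2C'\delta .
\]
The case $n=N$ is the first estimate in \eqref{main}.

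It follows that $\eta\le C\delta$ when $N-k_0<n\le N$. Let $\mu_n$ be the joint law at time $t$ of all the particles of the $n$-system, and let $\mu_n'$ be the law of $(Z_1,\dots,Z_{n-1},Z)(t)$ under $\bP$. By \eqref{same} and Lemma \ref{lem31},
\begin{align*}
\|\mu_n-\mu_n'\|_{TV}&\le2\tP(\tau\le t)+\bE|L(T)-1|,\\
\|\mu_n'-\mu_{n-1}\otimes f(t)\|_{TV}&\le\bP(\tau\le t)+\bE\|g(t)-f(t)\|_1 .
\end{align*}
Both right-hand sides are at most $C\sqrt\delta$, since $g-f$ is supported in a fixed bounded set. Therefore $\|\mu_N-\mu_{N-k}\otimes f(t)^{\otimes k}\|_{TV}\le Ck\sqrt\delta$ for $k\le k_0$. Integrating out the first $N-k$ particles and using exchangeability, we obtain the second estimate in \eqref{main}. For $k>k_0$ it is trivial, because $k\sqrt\delta\ge1$. The last assertion of the theorem holds since $\chi_\ep*F\to F$ in $C([0,T];L^2)$.
\end{proof}

\subsection{Particles without noise}

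Let $\nu=0$. We compare trajectories as in \cite{lp}, from which we also take the way a logarithmic loss is reduced to its square root. The use of retarded fields follows \cite{go,la}.

Recall the Li\'enard-Wiechert formula (\cite{sp}). If $P$ is piecewise $C^1$, then $\Phi[Z]=\varphi_\ep*\Phi_0$, where
\begin{equation}\label{LW}
\Phi_0(t,x)=U_2\big(x-X(\sigma),P(\sigma)\big)+U_1\big(x-X(\sigma),P(\sigma)\big)\dot P(\sigma).
\end{equation}
The retarded time $\sigma$ is defined by $t-\sigma=|x-X(\sigma)|$. The function $U_i(y,p)$ is smooth for $y\ne0$ and homogeneous of degree $-i$ in $y$.

\begin{lemma}\label{lem43}
Let $\bar Z$ be a characteristic of \eqref{V} issued from the support of $f_0$, and let $Z$ be a $C^1$ path on $[0,t]$ with $Z(0)=\bar Z(0)$. Suppose that $|\dot P-\dot{\bar P}|\le d_2$, where $d_2$ is nondecreasing, vanishes at negative times and satisfies $d_2(t)\le\ep/(1+T)^2$. Put $d_1(t)=\int_0^td_2$ and $d_0(t)=\int_0^td_1$. Then, for $|x|\le R$ and $r=|x-\bar X(t)|+\ep$,
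\[
|\Phi[Z]-\Phi[\bar Z]|(t,x)\le C\Big(\frac{d_0(t)}{r^3}+\frac{d_1(t)}{r^2}+\frac{d_2(t-cr)}r\Big).
\]
\end{lemma}

\begin{proof}
Up to time $t$ we have $|X-\bar X|\le d_0(t)\le\ep$ and $|P-\bar P|\le d_1(t)\le\ep$. In particular $|P|\le R$. Let $C_1$ be a large constant. If $r\le C_1\ep$, only the times $t-s\le C\ep$ contribute to \eqref{Phi}. The bound then follows from $|\na_y\cY_\ep|\le C\ep^{-4}$ and $|\na_p\cY_\ep|\le C\ep^{-3}$.

If $r>C_1\ep$, we use \eqref{LW} at the points $x'$ with $|x'-x|\le2\ep$. Let $\sigma,\bar\sigma$ be the two retarded times. The function $|x'-\bar X(s)|-(t-s)$ has slope at least $1-\bar v$, vanishes at $\bar\sigma$, and is at most $d_0(t)$ in absolute value at $\sigma$. Hence
\[
|\sigma-\bar\sigma|+|X(\sigma)-\bar X(\bar\sigma)|\le Cd_0(t),\qquad |P(\sigma)-\bar P(\bar\sigma)|\le d_1(t)+Cd_0(t).
\]
For $C_1$ large, $t-\sigma$ and $t-\bar\sigma$ are both comparable to $r$. The times $\sigma$ and $\bar\sigma$ have the same sign, since the paths agree for $s\le0$. As $\dot{\bar P}$ is bounded and Lipschitz on $[0,T]$,
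\[
|\dot P(\sigma)-\dot{\bar P}(\bar\sigma)|\le d_2(t-cr)+Cd_0(t).
\]
The lemma follows from the homogeneity of $U_1,U_2$ and from $r\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
One has $F^*+\bE\Phi[\bar Z_1]=\varphi_\ep*F$, since both sides solve Maxwell's equations with the same current and initial value. We claim that, with probability at least $1-C/N$, for all $t\le T$, $|x|\le R$ and $r\ge\ep$,
\begin{gather}
\#\{i:|x-\bar X_i(t)|\le r\}\le CNr^3,\label{count}\\
\Big|F^*+\frac1N\sum_i\Phi[\bar Z_i]-\varphi_\ep*F\Big|(t,x)\le C\sqrt{\kappa\log N}.\label{fluct}
\end{gather}
It suffices to check this for dyadic $r$ and on a grid in $(t,x)$ of cardinality polynomial in $N$. Indeed, the speeds are less than one, and $\Phi[\bar Z_i]$ has Lipschitz constant at most $C\ep^{-4}$ by \eqref{Phi}. Since $\rho$ is bounded and $N\ep^3\ge N^{1-3\gamma}$, \eqref{count} follows from Chernoff's bound. By \eqref{LW}, $|\Phi[\bar Z_i]|\le C(|x-\bar X_i(t)|+\ep)^{-2}$. These independent variables are thus bounded by $C\ep^{-2}$ and have variance at most $C/\ep$. By Bernstein's inequality, their average deviates from its mean by at most
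\[
C\sqrt{\kappa\log N}+C\frac{\log N}{N\ep^2}\le C'\sqrt{\kappa\log N},
\]
outside an event of probability smaller than any prescribed power of $1/N$. This proves the claim.

Assume \eqref{count} and \eqref{fluct}. Put $\zeta=\ep^2+\sqrt{\kappa\log N}$ and
\[
d_2(t)=\max_i\sup_{0\le s\le t}|\dot P_i(s)-\dot{\bar P}_i(s)|,
\]
with $d_2=0$ for $t<0$. This function is continuous on $[0,T]$. Since $\varphi$ is even, $|\varphi_\ep*F-F|\le C\ep^2$, and so $d_2(0)\le C\zeta$. The condition $\ep\ge N^{-\gamma}$ gives $\zeta\le C\ep^{1+c}$.

For $\ep_0$ small, let $[0,t_*]\subset[0,T]$ be the largest interval on which $d_2\le\ep/(1+T)^2$. We have
\[
\dot P_i-\dot{\bar P}_i=K[\chi_\ep*F_N-F](t,Z_i)+K[F](t,Z_i)-K[F](t,\bar Z_i).
\]
Use \eqref{split}, \eqref{fluct} and Lemma \ref{lem43}, and sum over dyadic shells with \eqref{count}. For $t\le t_*$ this gives
\[
d_2(t)\le C\zeta+C|\log\ep|\,d_0(t)+Cd_1(t)+C\sum_{r\in2^{\mathbb Z}}r^2d_2(t-cr).
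\]
Let $\lambda=C_2\sqrt{|\log\ep|}$ and $d_*=\sup_{t\le t_*}e^{-\lambda t}d_2(t)$. Since $\sum_rr^2e^{-c\lambda r}\le C\lambda^{-2}$,
\[
d_*\le C\zeta+C\Big(\frac{|\log\ep|+1}{\lambda^2}+\frac1\lambda\Big)d_*\le C\zeta+\frac{d_*}2
\]
if $C_2$ is large. Thus $d_2(t_*)\le2C\zeta e^{\lambda T}=o(\ep)$ as $\ep\to0$. For $\ep_0$ small this forces $t_*=T$, and the theorem follows by integration in time.
\end{proof}

\begin{rmk}
Theorem \ref{th2} remains true if $F^{(y,p)}$ is replaced in \eqref{N3} by the electrostatic field $F^{(y,0)}$. This adds to $\Phi[Z_i]$ and $\Phi[\bar Z_i]$ the same free field, which depends on $Z_i(0)$ only. By Lemma \ref{lem21} it is bounded by $C\ep^{-2}$ and has second moment at most $C/\ep$. Hence \eqref{fluct} and the rest of the proof are unchanged.
\end{rmk}

\begin{rmk}
Our arguments do not cover the case where $\nu=0$ and $N^{-1}\ll\ep\le N^{-1/3}$. The change of measure of Section 4.1 has a cost of order $\kappa/\nu$, while the proof in Section 4.2 requires the fluctuation $\sqrt\kappa$ of the force to be smaller than $\ep$. This case is left open.
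\end{rmk}

\end{document}
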